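\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\cp}{\mathbb C\mathrm P}
\newcommand{\hp}{\mathbb H\mathrm P}
\newcommand{\m}{\mathrm{MCG}}
\newcommand{\T}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sign}{sign}

\title{Mapping class group of simply-connected $6$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

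\begin{document}

\begin{abstract}
We compute the mapping class group of every closed simply-connected smooth $6$-manifold $M$ in terms of two short exact sequences. Kreck and Su treated the case where $H_2(M)\cong\z$ and the cubic form is non-zero. The kernel of the Johnson-type homomorphism is a Witt group divided by characteristic numbers, and it is infinite as soon as $b_2(M)\ge7$. For torsion-free homology we express all terms by the cubic form, $w_2$, $p_1$ and $b_3$, and we give generators and all relations for the subgroup acting trivially on $H_2(M)$. We also compute the boundary Dehn twist. It can be non-trivial, which corrects the known answer for $b_2=1$: for example, the mapping class group of the quintic threefold has trivial center.
\end{abstract}

\maketitle

\section{Introduction}

The mapping class group of a surface is usually studied in three layers: the action on homology, the Johnson homomorphism on the Torelli group, and the Johnson kernel. In dimension $6$ all three layers are accessible to surgery. Kreck \cite{Kr79} determined them for $2$-connected manifolds. Kreck and Su \cite{KS} did so for simply-connected manifolds with $H_2\cong\z$ and non-zero cubic form, a class which contains the $3$-dimensional complete intersections.

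Less is known when $H_2$ is larger. For torsion-free $H_2$, Kreck \cite[Theorem 5b]{Kr18} gave a criterion for a diffeomorphism to be isotopic to the identity. Hain \cite{Ha} bounded the rank of the abelianized Torelli group of a K\"ahler threefold from below. Hu \cite{Hu} computed the Torelli group of a family of $S^2$-bundles over $\cp^2$.

In this paper we determine the three layers for all closed simply-connected $6$-manifolds, with no condition on the rank or the torsion of $H_2$. We replace the mapping torus by an open book and study the Seifert form of a coboundary. The surgery obstruction then becomes a Witt class. Every Witt class is realized by attaching handles, so that no model manifold has to be computed first.

The method also computes the Dehn twist along the boundary of an embedded disk. According to \cite[Theorem 9.4]{KS} this twist is trivial when $H_2\cong\z$, and this has been used in \cite{RW,KSZ}. We find that it is non-trivial for many spin manifolds, among them the quintic. Remark \ref{rem:check} gives a short proof of this which is independent of the rest of the paper.

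\section{Results}

\subsection{The setting}

Throughout, $M$ is a closed oriented simply-connected smooth $6$-manifold, and homology is integral unless stated otherwise. We write $\m(M)=\pi_0\mathrm{Diff}^+(M)$, and $\T(M)$ for the {\bf Torelli group}, the subgroup acting trivially on homology. Fix a disk $D\subset M$ and put $X=M-\mathring D$. Let $\m(M,D)$ and $\T(M,D)$ be the corresponding groups for diffeomorphisms of $X$ relative to $\partial X$.

The kernel of the surjection $\m(M,D)\to\m(M)$ is the image of the fundamental group of the oriented frame bundle of $M$. It is generated by the {\bf boundary twist} $\delta$, which rotates a collar of $\partial X$ by the non-trivial loop in $SO(6)$. So $\delta^2=1$, and $\delta=1$ if $M$ is not spin.

Let $\pi=H_2(M)$, and let $w\colon\pi\to\z/2$ be given by $w_2(M)$. The normal $2$-type $B\to BSO$ of $M$ is the homotopy pullback of
$$K(\pi,2)\stackrel{w}{\longrightarrow}K(\z/2,2)\stackrel{w_2}{\longleftarrow}BSO.$$
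We write $\Omega_n$ for its bordism groups. The identity of $\pi$ determines a $B$-structure $\nu\colon M\to B$, which is $3$-connected. As $\pi_3(B)=0$, we have $H_3(B)=0$. Put
$$P=H_4(B),\qquad Q=P/\nu_*H_4(M),\qquad E=H_4(B,M)\cong\pi_4(B,X).$$
These finitely generated groups form an exact sequence
\begin{equation}\label{eq:E}
0\to Q\to E\stackrel{\partial}{\longrightarrow}H_3(M)\to0 .
\end{equation}
The intersection form of $M$ induces a skew-symmetric form $\lambda$ on $E$. Its radical $R$ is the preimage of the torsion subgroup $T\subset H_3(M)$. The form $\lambda$ has a quadratic refinement $\mu\colon E\to\z/2$, recalled in \S\ref{sec:book}. It is linear on $R$ and non-zero on $Q$. We denote its kernels on these groups by $R_0$ and $Q_0$.

Let $\gamma\colon A\to\Gamma(A)$ be Whitehead's universal quadratic map on an abelian group $A$ \cite{Wh}, and put $[a,a']=\gamma(a+a')-\gamma(a)-\gamma(a')$. If $A$ is free, $\Gamma(A)$ is the group of symmetric bilinear forms on $A^*$ and $\gamma(a)=a\otimes a$.

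\begin{defn}
Let $A$ be a finitely generated abelian group with a non-zero homomorphism $\mu\colon A\to\z/2$. We define $\Sigma(A)\subset\z\oplus\Gamma(A)$ to be the subgroup generated by the elements $(1,\gamma(a))$ with $\mu(a)=1$.
\end{defn}

Proposition \ref{prop:witt} describes $\Sigma(A)$ by congruences.

Let $\iota\in H^4(B;P)=\Hom(P,P)$ be the identity, and let $\mathfrak P\colon H^4(-;P)\to H^8(-;\Gamma(P))$ be the Pontrjagin square \cite{Wh,Th}. Using the map $P\to R$ we define
$$\Phi\colon\Omega_8\to\z\oplus\Gamma(R),\qquad \Phi(Y)=\big(\sign Y,\ \langle\mathfrak P(\iota),[Y]\rangle\big).$$

Suppose that $M$ is spin, so that $B=K(\pi,2)\times B\mathrm{Spin}$. The class $p_1/2$ extends to $B\mathrm{Spin}^c$ as $(p_1+c_1^2)/2$. This extends $\iota$ and $\Phi$ to spin$^c$ manifolds over $K(\pi,2)$. Let $\eta_M\in\Omega_7$ be the class of $M\times S^1$ with the non-bounding spin structure on $S^1$. If $\eta_M=0$, we choose a null-bordism and close it up with $M\times D^2$. The result $Y_M$ is a spin$^c$ manifold over $K(\pi,2)$, with $c_1$ dual to $M\times\{0\}$. Its bordism class is well defined modulo $\Omega_8$. If $M$ is not spin we put $\eta_M=0$.

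\begin{defn}
Let $\Lambda(M)\subset\z\oplus\Gamma(R)$ be the subgroup generated by $\Phi(\Omega_8)$ and, if $M$ is spin with $\eta_M=0$, by $\Phi(Y_M)$.
\end{defn}

\subsection{The mapping class group via the Torelli group}

Let $\mathcal A(M)$ be the group of pairs of automorphisms of $H_2(M)$ and $H_3(M)$ which preserve $w$, the class $[M,\nu]\in\Omega_6$, the intersection form, and the linking pairing of the torsion subgroups.

An element $f\in\T(M)$ has two primary invariants, defined in \S\ref{sec:book}. The first is the {\bf variation} $v(f)\colon H_3(M)\to Q$, which records the action of $f$ on the extension (\ref{eq:E}). The second is the bordism class $b(f)\in\Omega_7/\langle\eta_M\rangle$ of the mapping torus.

They are related as follows. Restriction to $M$ and Poincar\'e duality identify $H^3(B)$ with $T$. So the cap product with the fundamental class of $z\in\Omega_7$ gives a homomorphism $\kappa(z)\colon T\to P\to Q$; its sign is fixed in Lemma \ref{lem:cap}. Put
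$$\mathcal V(M)=\{(v,z)\in\Hom(H_3(M),Q_0)\times\Omega_7/\langle\eta_M\rangle\ \mid\ v|_T=\kappa(z)\}.$$

\begin{thm}\label{thm:main}
Let $M$ be any closed simply-connected $6$-manifold. There are short exact sequences
\begin{equation}\label{seq:1}
1\to\T(M)\to\m(M)\to\mathcal A(M)\to1,
\end{equation}
\begin{equation}\label{seq:2}
1\to\K(M)\to\T(M)\stackrel{(v,b)}{\longrightarrow}\mathcal V(M)\to0 .
\end{equation}
The group $\Lambda(M)$ is contained in $\Sigma(R)$, and
$$\K(M)\cong\Sigma(R)/\Lambda(M).$$
The same holds for $(M,D)$, with $\Omega_7$ in place of $\Omega_7/\langle\eta_M\rangle$ and with kernel $\K(M,D)\cong\Sigma(R)/\Phi(\Omega_8)$.
\end{thm}

The sequence (\ref{seq:1}) is essentially a form of the classification of Wall, Jupp and Zhubr \cite{Wa,Ju,Zh}. The new content is (\ref{seq:2}) and the formula for its kernel. When $H_2(M)$ has torsion we leave the answer in terms of $\Omega_6$, $\Omega_7$ and $\Omega_8$. Otherwise the bordism groups can be eliminated.

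\subsection{Manifolds with torsion-free homology}

Let $H_2(M)$ be free. Choose an integral lift $c\in H^2(M)$ of $w_2(M)$, with $c=0$ if $M$ is spin and $c$ primitive otherwise. Then $B\simeq K(\pi,2)\times B\mathrm{Spin}$. In terms of tangential Pontrjagin classes,
$$H^4(B)=\Sym^2H^2(M)\oplus\z p,\qquad p=(p_1+c^2)/2 .$$
The group $P$ is dual to $H^4(B)$, and $\mu|_P$ is evaluation on $p$ modulo $2$. The group $R=Q$ is the quotient of $P$ by the functionals $a\mapsto\langle ax,[M]\rangle$ for $x\in H^2(M)$. A symmetric bilinear form on $H^4(B)$ is an element of $\Gamma(P)$, and so it has an image in $\Gamma(Q)$. For spin $M$ we put
$$\chi_M(x)=\langle x^3/6-p_1x/24,[M]\rangle\in\z .$$

\begin{thm}\label{thm:free}
Let $H_2(M)$ be free.
\begin{enumerate}
\item $\mathcal A(M)$ is the product of $\Sp(b_3(M),\z)$ and the group of automorphisms of $H^2(M)$ which preserve the cubic form, $w_2$ and $p_1$.
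\item $\mathcal V(M)=\Hom(H_3(M),Q_0)$.
\item $\Lambda(M)$ consists of the images of the pairs $\big(\int L_2,\ (a,a')\mapsto\int aa'\big)$. Here $\int\colon H^8(B;\q)\to\q$ runs through the linear forms such that $\int L_2\in\z$ and
\begin{equation}\label{eq:index}
\int e^{x+c/2}\hat A+\frac{\epsilon}{2}\,\chi_M(x)\in\z\quad\text{for all }x\in H^2(M),
\end{equation}
for some $\epsilon\in\{0,1\}$ if $M$ is spin, and for $\epsilon=0$ otherwise. The forms with $\epsilon=0$ give $\Phi(\Omega_8)$.
\item $\K(M)$ is the center of the subgroup of $\m(M)$ acting trivially on $H_2(M)$.
\end{enumerate}
\end{thm}

If $H_2(M)\cong\z$ and the cubic form is non-zero, we recover the exact sequences and the statement on the center in \cite[Theorem 2.3]{KS}. The forms with $\epsilon=1$ come from the boundary twist, and they change the kernel.

\begin{thm}\label{thm:one}
Let $M$ be spin with $H_2(M)\cong\z$, and let $x$ generate $H^2(M)$. Write $\langle x^3,[M]\rangle=d$ and $\langle p_1x,[M]\rangle=4d+24l$. Then $\delta\ne1$ if and only if $d$ is odd and $4\nmid l$. For odd $d$ the $2$-primary parts of the kernels are
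$$\K(M,D)_{(2)}\cong\z/\gcd(2l,4),\qquad\K(M)_{(2)}\cong\z/\gcd(l,4).$$
For the quintic $X_5\subset\cp^4$ we have $\K(X_5,D)=\langle\delta\rangle\cong\z/2$ and $\K(X_5)=0$. Hence $\m(X_5)$ has trivial center and is residually finite.
\end{thm}

\subsection{Properties of the Torelli group}

Here $M$ is again arbitrary. Put $r=b_2(M)$, and let $\mathfrak q$ be the kernel of the cup product $\Sym^2H^2(M;\q)\to H^4(M;\q)$.

\begin{thm}\label{thm:rank}
The rank of $\K(M)$ is the dimension of the kernel of the multiplication
$$\Sym^2\mathfrak q\to\Sym^4H^2(M;\q).$$
The Torelli group is finite if and only if this map is injective and $b_3(M)=0$. If $r\ge7$, then $\K(M)$ is infinite.
\end{thm}

The same space of quadratic relations is the domain of the Bianchi--Massey tensor of Crowley and Nordstr\"om \cite{CNo}.

\begin{thm}\label{thm:ab}
If $b_3(M)>0$, the variation induces an isomorphism
$$H_1(\T(M);\q)\cong\Hom(H_3(M),Q)\otimes\q.$$
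If moreover $M$ is K\"ahler, this space has dimension $b_3(M)\big(\binom r2+1\big)$.
\end{thm}

Hain \cite{Ha} proved the lower bound $b_3(M)\binom r2$ for K\"ahler threefolds.

\subsection{Generators and relations}\label{sec:gen}

Let $\G\subset\m(M,D)$ be the subgroup acting trivially on $H_2(M)$. The invariant $b$ is defined on $\G$ with values in $\Omega_7$, and we denote its kernel by $\G_0$. If $H_2(M)$ is free, then $\Omega_7=0$ and $\G_0=\G$.

For each $x\in E$ with $\mu(x)=1$ we define a {\bf twist} $\mathbf t_x\in\G_0$. It is the monodromy created by attaching one handle along a $3$-sphere representing $x$. It acts on $E$ by the transvection $y\mapsto y+\lambda(y,x)x$.

Consider a word $\mathbf w=\mathbf t_{x_1}^{\epsilon_1}\cdots\mathbf t_{x_n}^{\epsilon_n}$ with $\epsilon_i=\pm1$. After inserting cancelling pairs we may assume that the $x_i$ generate $E$. On $F=\z^n$ define $\varphi\colon F\to E$ and a bilinear form $\beta$ by
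$$\varphi(e_i)=x_i,\quad\beta(e_i,e_i)=\epsilon_i,\quad\beta(e_i,e_j)=0,\quad\beta(e_j,e_i)=\lambda(x_i,x_j)\quad(i<j).$$
Put $F_R=\varphi^{-1}(R)$. If $\mathbf w$ acts trivially on $E$, then $V=F_R/F_R^\perp$ inherits a unimodular symmetric form $\beta_V$ and a map $\varphi\colon V\to R$. In this case we put
$$S(\mathbf w)=\big(\sign\beta_V,\ \Gamma(\varphi)(\beta_V^{-1})\big).$$

\begin{thm}\label{thm:gen}
The twists generate $\G_0$, and $\G/\G_0\cong\Omega_7$. A word $\mathbf w$ is trivial in $\m(M,D)$ if and only if it acts trivially on $E$ and $S(\mathbf w)\in\Phi(\Omega_8)$. It is trivial in $\m(M)$ if and only if it acts trivially on $E$ and $S(\mathbf w)\in\Lambda(M)$.
\end{thm}

For the manifolds of \cite{KS} we have $\G_0=\m(M,D)$, so this describes the whole mapping class group algebraically, extensions included. For general $M$ we do not determine the remaining extensions, by $\Omega_7$ and by the image in $\Aut H_2(M)$.

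\medskip
\noindent\textbf{Outline of the paper.} Section \ref{sec:pre} introduces open books and the algebra of forms. In Section \ref{sec:fill} we attach a Seifert form to a coboundary of an open book, and we use it to construct mapping classes from elements of $\Sigma(R)$. The exact sequences for $(M,D)$ are proved in Section \ref{sec:tor}, and the kernel is computed in Section \ref{sec:K}. Section \ref{sec:bd} passes from $(M,D)$ to $M$. Section \ref{sec:gp} contains the group theoretic consequences. The bordism groups for free $\pi$ are treated in the Appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{$B$-structures and open books}\label{sec:book}

The $B$-structures on a simply-connected oriented manifold $Y$ correspond to the homomorphisms $H_2(Y)\to\pi$ which pull $w$ back to $w_2(Y)$. The fibre of $B\to BSO$ has homotopy only in degrees $1$ and $2$. So a $B$-structure on $Y'\subset Y$ has at most one extension to $Y$ if $(Y,Y')$ is $2$-connected, and exactly one if the pair is $3$-connected. By surgery in the interior, the map from a compact $B$-manifold of dimension $7$ or $8$ to $B$ can be made $3$- or $4$-connected, respectively \cite[\S3]{Kr99}.

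An element $x\in E=\pi_4(B,X)$ is represented by an embedded $3$-sphere in $X$ with a null-homotopy in $B$. The null-homotopy gives a stable framing of the normal bundle. We let $\mu(x)\in\pi_3(SO)/\pi_3(SO(3))=\z/2$ be the obstruction to destabilizing it. This is the self-intersection form of \cite[\S5]{Kr99} (see also \cite[\S3.4]{RW}), and it satisfies
$$\mu(x+y)=\mu(x)+\mu(y)+\lambda(x,y)\pmod 2.$$
A generator of $\pi_4(B)=\pi_4(BSO)$ gives an element of $Q$ with $\mu=1$.

For a diffeomorphism $f$ of $X$ which is the identity near $\partial X$, the {\bf open book} is
$$N_f=\big(X\times\mathbb R/(x,t+1)\sim(f(x),t)\big)\ \cup\ \partial X\times D^2 .$$
Its {\bf pages} are the $X_t=X\times\{t\}$, and we identify $X$ with $X_0$. The manifold $N_f$ is simply-connected and $H_i(N_f,X)\cong H_{i-1}(X,\partial X)$. For $f\in\G$ we have $H_2(N_f)=H_2(X)$, so $\nu$ extends uniquely to a $B$-structure on $N_f$. We put $b(f)=[N_f]\in\Omega_7$. Note that $N_f$ is obtained from the closed mapping torus by one surgery.

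The groups $H_4(B,X_t)$ form a local system over the circle. Its monodromy is an automorphism $f_*$ of $E$. It preserves $\lambda$ and $\mu$, is the identity on $Q$, and covers the action of $f$ on $H_3(M)$. For $f\in\T(M,D)$ we may therefore write $f_*k=k+v(f)(\partial k)$ with $v(f)\in\Hom(H_3(M),Q_0)$.

Let $J$ be a short arc around $0$. If $N_{f_i}\subset\partial W_i$ for $i=1,2$, we can glue $W_1$ to $W_2$ along $X\times J$, reversing $J$. The two open books then merge into $N_{f_1f_2}$. Taking $W_i=N_{f_i}\times[0,1]$ shows that $b$, $v$ and $f\mapsto f_*$ are homomorphisms.

\begin{lem}\label{lem:cap}
Let $f\in\G$ and $k\in E$, and suppose that $f$ fixes $a=\partial k$. Then, up to a universal sign, $f_*k-k$ is the image in $Q$ of any class in $H_4(N_f)$ which meets the page in $a$. In particular, with the appropriate sign in the definition of $\kappa$,
$$f_*k=k+\kappa(b(f))(\partial k)\qquad\text{for all }k\in R.$$
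\end{lem}

\begin{proof}
Transport adds the cylinder $a\times[0,1]$ to a relative cycle representing $k$. Closing up the cylinder by a chain in $X$ gives a class in $H_4(N_f)$ which meets the page in $a$. Two such classes differ by a class from $H_4(X)$, which vanishes in $Q$.

An element $a\in T$ is dual to the restriction of a unique $u\in H^3(B)=\mathrm{Ext}(\pi,\z)$, so it is fixed by $f$. The class $u\cap[N_f]$ meets the page in $\pm a$.
\end{proof}

\subsection{Forms over an abelian group}

Let $A$ be a finitely generated abelian group with a non-zero homomorphism $\mu\colon A\to\z/2$. An {\bf $A$-form} is a triple $(V,\beta,\varphi)$. Here $\beta$ is a unimodular symmetric form on a finitely generated free abelian group $V$, and $\varphi\colon V\to A$ is a homomorphism with $\beta(y,y)\equiv\mu\varphi(y)\pmod2$. We write $-V$ for $(V,-\beta,\varphi)$.

A {\bf sublagrangian} is a direct summand $U\subset V$ on which $\beta$ and $\varphi$ vanish. The {\bf reduction} $U^\perp/U$ is again an $A$-form. A sublagrangian of half rank is a {\bf Lagrangian}, and a form with a Lagrangian is {\bf metabolic}. We regard $\beta^{-1}$ as an element of $\Gamma(V)$ and put
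$$S(V)=\big(\sign\beta,\ \Gamma(\varphi)(\beta^{-1})\big)\in\z\oplus\Gamma(A).$$

This invariant is additive. It vanishes if $V$ has a Lagrangian $L$, because then $\beta^{-1}$ is a combination of terms $\gamma(u)$ and $[u,y]$ with $u\in L$. This argument does not use the parity condition. It follows that $S$ is unchanged by reduction, since the diagonal copy of $U^\perp$ is a Lagrangian of $V\oplus-(U^\perp/U)$.

We need two examples. For $\mu(a)=1$, let $\langle a\rangle$ be the form on $\z$ with $\beta(1,1)=1$ and $\varphi(1)=a$. For $\mu(u)=0$ and $n\equiv\mu(y)\pmod 2$, let $H(u,y,n)$ be the form with matrix $\left(\begin{smallmatrix}0&1\\1&n\end{smallmatrix}\right)$ whose basis is mapped to $u,y$. Then
\begin{equation}\label{eq:H}
S\langle a\rangle=(1,\gamma(a)),\qquad S(H(u,y,n))=(0,[u,y]-n\gamma(u)).
\end{equation}
The form $V\oplus\langle a\rangle\oplus-\langle a\rangle$ is odd and indefinite. So it is {\bf diagonal}, that is, a sum of forms $\pm\langle a_i\rangle$ \cite[II.4]{MH}. Hence the set of values of $S$ is $\Sigma(A)$.

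The next result identifies $\Sigma(A)$ with the Witt group of $A$-forms. This identification is due to Crowley and Nagy \cite{CNa}. We include a proof, since we also need parts (1) and (2).

\begin{prop}\label{prop:witt}
\begin{enumerate}
\item Let $A$ be free and let $m\in A^*$ lift $\mu$. Then $\Sigma(A)$ consists of the pairs $(\sigma,\psi)$ with $\psi(m,m)\equiv\sigma\pmod8$ and $\psi(\xi,\xi)\equiv\psi(\xi,m)\pmod2$ for all $\xi\in A^*$.
\item Let $A=\tilde A/N$ with $\tilde A$ free of finite rank. The kernel of the surjection $\Sigma(\tilde A)\to\Sigma(A)$ is generated by the $S(H(u,y,n))$ with $u\in N$.
\item If $S(V)=0$, then $V\oplus V'$ is metabolic for some metabolic diagonal form $V'$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The generators of $\Sigma(A)$ satisfy the congruences, and the subgroup defined by them is independent of $m$. Choose a basis $e_0,e_1,\dots$ such that we can take $m=e_0^*$. Then this subgroup is generated by $(1,\gamma(e_0))$, by $(0,[2e_0,2e_0])$, and by $(0,[e_i,e_j])$ and $(0,[e_i,e_0]-\gamma(e_i))$ for $i,j\ge1$. All of these occur in (\ref{eq:H}).

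(2) The kernel of $\Gamma(\tilde A)\to\Gamma(A)$ is generated by the $\gamma(u)$ and $[u,y]$ with $u\in N$ \cite{Wh}. Modulo the stated elements, $[u,y]$ is a multiple of $\gamma(u)$, and $\gamma$ is additive on $N$. So an element of our kernel is congruent to $(0,\gamma(u))$ for a single $u\in N$. This pair lies in $\Sigma(\tilde A)$, and $m(u)$ is even. The second congruence in (1) gives $u=2y$ for some $y$, and then the first gives $\mu(y)=0$. Thus $(0,\gamma(u))=(0,[u,y])=S(H(u,y,0))$.

(3) Lift $\varphi$ to $\tilde\varphi\colon V\to\tilde A$. The forms $H(u,y,n)$ with $u\in N$ are metabolic over $A$. By (2), after adding such forms and their negatives we have $S(V)=0$ over $\tilde A$. After adding forms $\langle a\rangle\oplus-\langle a\rangle$, the map $\tilde\varphi$ is onto and the total added form is diagonal.

The image $U$ of $\tilde\varphi^*\colon\tilde A^*\to V^*\cong V$ is now a summand with $U^\perp=\ker\tilde\varphi$. It is isotropic because $\Gamma(\tilde\varphi)(\beta^{-1})=0$. The reduction $U^\perp/U$ has $\varphi=0$, so it is even, and its signature is $0$. It therefore has a Lagrangian \cite[II.5]{MH}, whose preimage is a Lagrangian of $V$.
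\end{proof}

\section{Fillings and their Seifert forms}\label{sec:fill}

In this section we combine Kreck's modified surgery \cite{Kr99} with Seifert forms, which are familiar from knot cobordism and open books \cite{Le,Ka,Qu}. A Lagrangian plays the role of an elementary obstruction in \cite{Kr99}.

\subsection{The form of a filling}

A {\bf filling} of $f\in\m(M,D)$ is a compact oriented $8$-manifold $W$ with $\partial W=N_f$ such that $(W,X)$ is $3$-connected. It has a unique $B$-structure extending $\nu$, so its existence implies $f\in\G_0$. We put $F=H_4(W,X)$ and let $\varphi\colon F\to E$ be the induced map.

We call $W$ {\bf full} if $\varphi$ is onto, or equivalently if $W\to B$ is $4$-connected. Since $\pi_3(B)=0$, surgery turns every $B$-null-bordism of $N_f$ into a full filling.

For $x\in F$ let $x_t\in H_4(W,X_t)$ be the class obtained by transport along the pages. The {\bf Seifert form} is the intersection number
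$$\beta(x,y)=x_s\cdot y_t\qquad(s<t<s+1).$$
Write $N_f=(X\times J)\cup C$, where $C$ is the closure of the complement. Both pieces deformation retract to pages, and $H_i(W,X\times J)\cong H^{8-i}(W,C)$. Hence $H_i(W,X)=0$ for $i\ne4$, the group $F$ is free, and $\beta$ is unimodular.

\begin{lem}\label{lem:seifert}
With a suitable universal orientation convention for $N_f$,
$$\beta(y,x)-\beta(x,y)=\lambda(\varphi x,\varphi y),\qquad\beta(x,x)\equiv\mu(\varphi x)\pmod2 .$$
\end{lem}

\begin{proof}
The first difference is $x_0\cdot y_{-t}-x_0\cdot y_t$ for small $t>0$. When the boundary of $y$ passes through the page $X_0$, the intersection number changes by $\pm\,\partial x\cdot\partial y$. The sign depends only on the orientation convention.

For the second formula, represent $x\in\pi_4(W,X)$ by an immersed disk whose boundary is embedded in $X$. Choose a normal framing of this sphere in $X$, and add the direction normal to the page. The result differs from the framing given by the disk by some $\alpha\in\pi_3(SO(4))$. Modulo $2$, the number $\beta(x,x)$ is the Euler number of $\alpha$, and $\mu(\varphi x)$ is the stable class of $\alpha$. Now we use the standard fact that
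\begin{equation}\label{eq:so4}
(\text{stable class},\ \text{Euler number})\colon\pi_3(SO(4))\to\z\oplus\z
\end{equation}
is injective, with image the pairs of equal parity.
\end{proof}

Sublagrangians, reductions and Lagrangians of $(F,\beta,\varphi)$ are defined as for $A$-forms. By the lemma, the left and right orthogonal complements of a subgroup of $\varphi^{-1}(R)$ agree.

\begin{lem}\label{lem:surgery}
\begin{enumerate}
\item Every reduction of the form of a full filling of $f$ is the form of a filling of $f$.
\item The form of every filling of $f$ is a reduction of the form of a full filling of $f$.
\item If the form of a filling of $f$ has a Lagrangian, then $f=1$ in $\m(M,D)$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a filling $W$ with disjoint framed $4$-spheres $u_1,\dots,u_k$ in its interior. Let $W^\circ$ be the complement of their tubular neighbourhoods, and let $W'$ be the result of surgery. There is an exact sequence
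$$0\to H_4(W^\circ,X)\to F\xrightarrow{\ \beta(-,u_i)\ }\z^k\to H_3(W^\circ,X)\to0 .$$
The manifold $W'$ arises from $W^\circ$ by attaching $5$-cells along parallel copies of the $u_i$, and $8$-cells. So $W'$ is a filling exactly when the $u_i$ are a basis of a summand $U\subset F$. Its form is then $U^\perp/U$, because the two $B$-structures agree on $W^\circ$ by uniqueness.

(1) If $W$ is full, $\ker\varphi$ is the image of $H_5(B,W)\cong\pi_5(B,W)$. So a basis of a sublagrangian is represented by $4$-spheres which are null-homotopic in $B$ and have vanishing intersection numbers. The Whitney trick makes them disjointly embedded. Their normal bundles are stably trivial with Euler number $0$, hence trivial by (\ref{eq:so4}). We do surgery on them.

(2) Let $W'$ be a filling. Surgeries on $3$-spheres representing generators of $\pi_4(B,W')$ give a full filling $W$. The belt spheres are null-homotopic in $B$, and surgery on them recovers $W'$.

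(3) By (2) there is a full filling whose form has a Lagrangian, namely the preimage of the given one. By (1) there is a filling with $F=0$. This is an $h$-cobordism relative to the boundary between $X\times J$ and $C$. The $h$-cobordism theorem gives a pseudo-isotopy from the identity to $f$ relative to $\partial X$. Cerf's theorem \cite{Ce} gives an isotopy.
\end{proof}

\begin{lem}[Picard--Lefschetz formula]\label{lem:PL}
Let $(F,\beta,\varphi)$ be the form of a filling of $f$. For $k\in E$ let $z_k\in F$ be the element with $\beta(z_k,y)=\lambda(k,\varphi y)$ for all $y\in F$. Then $f_*k=k+\varphi(z_k)$.
\end{lem}

\begin{proof}
Define $h\colon F\to F$ by $(hx)_0=x_1$. Then $\varphi h=f_*\varphi$, and
$$\beta(hx,y)=x_1\cdot y_{1/2}=\beta(y,x).$$
By Lemma \ref{lem:seifert}, $z_{\varphi x}=hx-x$. This proves the formula for full fillings. The element $z_k$ is orthogonal to every sublagrangian, so the formula passes to reductions. Now apply Lemma \ref{lem:surgery}(2).
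\end{proof}

\subsection{Construction of fillings}

\begin{lem}\label{lem:build}
\begin{enumerate}
\item Let $F_1$ and $F_2$ be the forms of fillings of $f_1$ and $f_2$. Then $f_1f_2$ has a filling whose form is $F_1\oplus F_2$, with the given structure on the summands and with $\beta(F_1,F_2)=0$.
\item Let $x\in E$ with $\mu(x)=1$, and let $\epsilon=\pm1$. Some element of $\G_0$ has a filling with $F=\z$, $\beta(1,1)=\epsilon$ and $\varphi(1)=x$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Glue the fillings $W_1$ and $W_2$ along $X\times J$. Then $F=F_1\oplus F_2$ by excision. As base page we take the end of $X\times J$ at which, in the positive direction, the pages leave $W_1$ and enter $W_2$. For $x\in F_1$, $y\in F_2$ and small $t>0$, the classes $x_{-t}$ and $y_t$ are represented by disjoint chains in $W_1$ and $W_2$.

(2) Represent $x$ by a stably framed embedded $3$-sphere in a page of $\partial(X\times D^2)$, away from $X\times J$. Since $\mu(x)=1$, by (\ref{eq:so4}) the stable framing comes from a framing of the rank $4$ normal bundle whose Euler number relative to the page is $1$, and also from one where it is $-1$. Attach a $4$-handle with the appropriate one of these framings. We obtain a $B$-manifold $W$ in which $H_*(W,X)$ is a copy of $\z$ in degree $4$, with $\varphi(1)=x$ and $\beta(1,1)=\epsilon$. Here $\beta$ is computed with two pages in $X\times J$.

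Write $\partial W=(X\times J)\cup C$, and let $X_t$ be an end of $X\times J$. The map
$$H_4(W,X_t)\to H_4(W,C)\cong H_4(W,X\times J)^*$$
is adjoint to $\beta$, so it is an isomorphism. Hence $H_*(C,X_t)=0$. Since $C$ is simply-connected, it is a relative $h$-cobordism and therefore a product. So $\partial W$ is an open book with page $X$.
\end{proof}

Call a subgroup $A\subset E$ {\bf admissible} if $\lambda$ vanishes on $A$ and $\mu$ does not. Then $\mu|_A$ is linear. If a filling has $\varphi(F)\subset A$, its form is an $A$-form by Lemma \ref{lem:seifert}. We call it an {\bf $A$-filling}.

\begin{prop}\label{prop:theta}
For admissible $A$, every element of $\Sigma(A)$ equals $S(F)$ for some $A$-filling. There is a homomorphism
$$\Theta_A\colon\Sigma(A)\to\G_0$$
such that $\Theta_A(S(F))=f$ whenever $F$ is the form of an $A$-filling of $f$. These homomorphisms are compatible with inclusions of admissible subgroups, and $g\Theta_A(s)g^{-1}=\Theta_{g_*A}(g_*s)$ for $g\in\G$.
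\end{prop}

\begin{proof}
For $A$-fillings the sum in Lemma \ref{lem:build}(1) is orthogonal. So every diagonal form is the form of an $A$-filling, which gives the first claim.

Suppose that $f$ has an $A$-filling with $S(F)=0$. By Proposition \ref{prop:witt}(3) there is a metabolic diagonal form $V'$ such that $F\oplus V'$ is metabolic. Let $V'$ be the form of a filling of $f'$. Lemma \ref{lem:surgery}(3) gives $f'=1$ and $ff'=1$, so $f=1$.

Now let $f_1$ and $f_2$ have $A$-fillings with the same invariant $s$. Choose $f_3$ with an $A$-filling of invariant $-s$. Then $f_1f_3=1=f_2f_3$. So $\Theta_A$ is well defined, and it is additive by Lemma \ref{lem:build}(1). Compatibility with inclusions is clear. Reparametrizing the pages by $g$ turns a filling of $f$ into a filling of $gfg^{-1}$ and replaces $\varphi$ by $g_*\varphi$.
\end{proof}

For $\mu(x)=1$ we define $\mathbf t_x=\Theta_{\z x}(1,\gamma(x))$. Thus $\mathbf t_x^{\epsilon}$ is the mapping class of Lemma \ref{lem:build}(2). By Lemma \ref{lem:PL}, $\mathbf t_x$ acts on $E$ by $y\mapsto y+\lambda(y,x)x$.

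\section{The Torelli group $\T(M,D)$}\label{sec:tor}

Let $U(E)$ be the group of automorphisms of $E$ which preserve $\lambda$ and $\mu$ and are the identity on $R$. By Lemma \ref{lem:cap}, $\G_0$ acts on $E$ through $U(E)$.

\begin{lem}\label{lem:U}
There is an exact sequence
$$0\to\Hom(E/R,R_0)\to U(E)\to\Sp(E/R)\to1,$$
and the images of the twists generate $U(E)$.
\end{lem}

\begin{proof}
The description of the kernel is immediate. Since $\mu|_R\ne0$, every element of $E/R$ has a lift $x$ with $\mu(x)=1$. So the twists induce all transvections of $E/R$, and these generate the symplectic group. For $u\in R_0$, the element $\mathbf t_{x+u}\mathbf t_x^{-1}$ acts by $y\mapsto y+\lambda(y,x)u$. These maps generate the kernel.
\end{proof}

The next lemma is a version of \cite[Theorem D]{Kr99} which keeps track of the bordism class.

\begin{lem}\label{lem:hcob}
Let $C$ be a $B$-bordism relative to the boundary between two $B$-structures on $X$, each inducing an isomorphism on $H_2$. Then $C$ is $B$-bordant relative to $\partial C$ to an $h$-cobordism.
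\end{lem}

\begin{proof}
Make $C\to B$ $3$-connected. Then $C$ is simply-connected and both ends map isomorphically on $\pi_2$. So $C$ has a handle decomposition with handles of index $3$ and $4$ only \cite{Sm}. The attaching spheres of the $3$-handles are null-homotopic. By general position and $\pi_2(SO(4))=0$, these handles are trivially attached. The same holds for the $4$-handles, seen as $3$-handles on the other end.

Hence the middle level is $X'=X\#\,n(S^3\times S^3)$, and there are $n$ handles of each index. The belt spheres $b_1,\dots,b_n$ of the $3$-handles are a basis of an isotropic summand of $H_3(X')/\text{torsion}$. So are the attaching spheres $a_1,\dots,a_n$ of the $4$-handles.

The normal $2$-type of $X'$ is $B$. By Lemma \ref{lem:U} applied to $X'$, there is a diffeomorphism $g$ of $X'$, trivial on $H_2$, with $b(g)=0$ and $g_*a_i\cdot b_j=\delta_{ij}$. Cut $C$ along $X'$ and reglue by $g$. Since $b(g)=0$, the mapping cylinder of $g$ is $B$-bordant relative to the boundary to $X'\times[0,1]$. So the bordism class of $C$ is unchanged. The handles now cancel algebraically.
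\end{proof}

\begin{prop}\label{prop:seq}
The homomorphism $b\colon\G\to\Omega_7$ is onto, and the two sequences of Theorem \ref{thm:main} for $(M,D)$ are exact.
\end{prop}

\begin{proof}
For the first claim, apply Lemma \ref{lem:hcob} to the disjoint union of $X\times[0,1]$ and a closed $B$-manifold, and then use the $h$-cobordism theorem.

Diffeomorphisms act on $H_2$ and $H_3$ through $\mathcal A(M)$. By Poincar\'e duality, the kernel is the Torelli group. Let $(\alpha_2,\alpha_3)\in\mathcal A(M)$. There is a $B$-bordism from $(M,\nu)$ to $(M,\alpha_2\nu)$. We remove a neighbourhood of an arc joining its ends and apply Lemma \ref{lem:hcob}. This gives a diffeomorphism inducing $\alpha_2$.

So we may assume $\alpha_2=\id$, and then $\alpha_3$ is the identity on $T$. The map $R_0\to T$ is onto because $\mu|_Q\ne0$, and $E/R$ is free. By Lemma \ref{lem:U}, $\alpha_3$ therefore lifts to $U(E)$ and is induced by an element of $\G_0$. This proves (\ref{seq:1}).

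By Lemma \ref{lem:cap} we have $v(f)|_T=\kappa(b(f))$ for $f\in\T(M,D)$. Conversely let $(v,z)\in\Hom(H_3(M),Q_0)\times\Omega_7$ satisfy $v|_T=\kappa(z)$. Choose $g\in\G$ with $b(g)=z$. The automorphism $k\mapsto k+v(\partial k)$ of $E$ preserves $\lambda$ and $\mu$, and it agrees with $g_*$ on $R$. By Lemma \ref{lem:U} it equals $(g'g)_*$ for some $g'\in\G_0$. Then $g'g$ lies in $\T(M,D)$ and has invariants $(v,z)$.
\end{proof}

\section{Determination of $\K(M,D)$}\label{sec:K}

By definition, $\K(M,D)$ consists of the elements of $\G_0$ acting trivially on $E$.

\begin{lem}\label{lem:reduce}
The image of $\Theta_R$ is $\K(M,D)$. More precisely, let $W$ be a full filling of $f\in\K(M,D)$, and put $F_R=\varphi^{-1}(R)$. Then $F_R^\perp$ is a sublagrangian, and $V(W)=F_R/F_R^\perp$ is an $R$-form. As $W$ varies, the elements $S(V(W))$ run exactly through $\Theta_R^{-1}(f)$.
\end{lem}

\begin{proof}
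For an $R$-filling, all elements $z_k$ of Lemma \ref{lem:PL} vanish. So $\Theta_R$ takes values in $\K(M,D)$.

Every $f\in\K(M,D)$ has a full filling $W$. Since $\lambda$ is unimodular on $F/F_R=E/R$, the group $F_R^\perp$ consists of the elements $z_k$. We have $\varphi(z_k)=f_*k-k=0$. So $F_R^\perp$ is a sublagrangian, and its orthogonal complement is the summand $F_R$. By Lemma \ref{lem:surgery}(1), $V(W)$ is the form of an $R$-filling of $f$. Hence $f=\Theta_R(S(V(W)))$.

Conversely let $\Theta_R(s)=f$. There is an $R$-filling of $f$ with invariant $s$. By Lemma \ref{lem:surgery}(2), its form is a reduction $U^\perp/U$ of the form of a full filling $W$. From $U^\perp\subset F_R$ we get $F_R^\perp\subset U$. So $U^\perp/U$ is a reduction of $V(W)$, and $s=S(V(W))$.
\end{proof}

Next we compute $S(V(W))$ on a closed manifold.

\begin{lem}\label{lem:close}
Let $W$ be a full filling of $f\in\K(M,D)$. Let $Z$ be a compact oriented manifold with $\partial Z=N_f$, with $H^5(Z)=0$, and with $H_i(Z,X)=0$ for $i=3,4,5$. Put $Y=W\cup-Z$, and let $\iota_Y\in H^4(Y;P)$ extend the class $\iota$ on $W$. Then in $\z\oplus\Gamma(R)$ we have
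$$S(V(W))=\big(\sign Y,\ \langle\mathfrak P(\iota_Y),[Y]\rangle\big).$$
\end{lem}

\begin{proof}
We have $H_3(W)=0$ and $H_3(Y,W)\cong H^5(Z)=0$. So $H_3(Y)=0$, and $G=H_4(Y)$ is free with unimodular intersection form $\beta_Y$. The class $\iota_Y$ is a homomorphism $G\to P$. Let $g\colon G\to R$ be the induced map.

The Pontrjagin square is natural in the coefficient group, and for free coefficients it is the cup square. The cup square of the identity in $H^4(Y;G)$ evaluates to $\beta_Y^{-1}$. So the right-hand side is $S(G,\beta_Y,g)$. It suffices to find a Lagrangian in $V(W)\oplus(G,-\beta_Y,-g)$.

The long exact sequences of $(W,X)$ and $(Y,X)$ combine to an exact sequence
$$H_5(Y,X)\to H_4(W)\to F\oplus G\to H_4(Y,X)\to0 .$$
For $i=4,5$ we have $H_i(Y,X)\cong H_i(Y,Z)\cong H^{8-i}(W)$. The group $H^3(W)$ is finite, and $H^4(W)$ is free of the same rank as $H_4(W)$. So the image $L$ of $H_4(W)$ is a summand of half rank in $F\oplus G$. The form $\beta\oplus-\beta_Y$ and the map $(\varphi,-g)$ vanish on $L$. In particular $L=L^\perp$.

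Since $L\subset F_R\oplus G$, we get $F_R^\perp\subset L^\perp=L$. Then $L/F_R^\perp$ is the required Lagrangian.
\end{proof}

\begin{thm}\label{thm:KD}
We have $\Phi(\Omega_8)\subset\Sigma(R)$, and $\Theta_R$ induces an isomorphism $\Sigma(R)/\Phi(\Omega_8)\to\K(M,D)$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:reduce}, the kernel of $\Theta_R$ consists of the elements $S(V(W))$, where $W$ is a full filling of the identity. Apply Lemma \ref{lem:close} with $Z=X\times D^2$. It gives $S(V(W))=\Phi(Y)$ for the closed $B$-manifold $Y=W\cup-Z$. Every class in $\Omega_8$ arises in this way: add a representative to $X\times D^2$, and do surgery to obtain a full filling.
\end{proof}

\section{From $\K(M,D)$ to $\K(M)$}\label{sec:bd}

\subsection{The boundary twist}

\begin{prop}\label{prop:delta}
Let $M$ be spin. Then $v(\delta)=0$ and $b(\delta)=\eta_M$. If $\eta_M=0$, then $\Phi(Y_M)\in\Sigma(R)$ and $\delta=\Theta_R(\Phi(Y_M))$.
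\end{prop}

\begin{proof}
The twist $\delta$ is isotopic to the identity through diffeomorphisms which rotate $\partial X$. So $N_\delta$ is obtained from $M\times S^1$ by surgery on $D\times S^1$ with the twisted framing. This framing is compatible with the non-bounding spin structure on $S^1$. Hence the trace of the surgery is a $B$-bordism, and $b(\delta)=\eta_M$.

Let $Z$ be the union of $M\times D^2$ and this trace. Then $Z\simeq M\vee S^2$, so $Z$ satisfies the homological conditions of Lemma \ref{lem:close}. It is a spin$^c$ manifold over $K(\pi,2)$, compatibly with the $B$-structure on the trace. So $\iota$ extends over $Z$, and $H_4(N_\delta)\to P$ factors through $H_4(Z)=H_4(X)$. By Lemma \ref{lem:cap}, $v(\delta)=0$.

If $\eta_M=0$, choose a full filling $W$ of $\delta$. Up to orientation, $W\cup-Z$ is a choice of $Y_M$. The orientation does not matter because $\delta^2=1$. The claim follows from Lemmas \ref{lem:reduce} and \ref{lem:close} and Theorem \ref{thm:KD}.
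\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:seq} and Theorem \ref{thm:KD} prove the statement for $(M,D)$. If $M$ is not spin, then $\delta=1$ and we are done.

Let $M$ be spin. By Proposition \ref{prop:delta}, the invariants of $\delta$ are $(0,\eta_M)$, and in particular $\kappa(\eta_M)=0$. Dividing by $\delta$ gives (\ref{seq:1}) and (\ref{seq:2}), with
$$\K(M)=\K(M,D)/\big(\K(M,D)\cap\langle\delta\rangle\big).$$
The intersection is trivial if $\eta_M\ne0$. Otherwise it is generated by $\Theta_R(\Phi(Y_M))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}(1)--(3)]
We first verify the description of $\mu$. Let $W$ be a full filling, so that $H_4(W)\to P$ is onto. For $y\in H_4(W)$, Lemma \ref{lem:seifert} and the Wu formula give
$$\mu(\varphi y)\equiv y\cdot y\equiv\langle w_4+w_2^2,y\rangle\equiv\langle p,y\rangle\pmod2.$$
For the last step, note that $p$ is the class $p_1/2$ of the spin bundle obtained from $TW$ by adding the line bundle with Chern class $c$.

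By Lemma \ref{lem:67}, $\Omega_7=0$, and $[M,\nu]$ is determined by the cubic form and $p_1$. This gives (1) and (2).

As $P$ is free, the second component of $\Phi(Y)$ is the image of the form $(a,a')\mapsto\langle aa',[Y]\rangle$. By Proposition \ref{prop:HS}, the linear forms with $\epsilon=0$ are exactly those given by closed $B$-manifolds.

Let $M$ be spin. Then $Y_M$ also defines a linear form on $H^8(B;\q)=H^8(K(\pi,2)\times BSO;\q)$. Its class $t=c_1$ is dual to $M$, which has trivial normal bundle. So $t^2=0$, and $\Phi(Y_M)$ is given by the formula in (3). By the index theorem,
$$\langle e^{x+t/2}\hat A,[Y_M]\rangle=\langle e^x\hat A,[Y_M]\rangle\pm\tfrac12\chi_M(x)$$
is an integer. So $Y_M$ satisfies (\ref{eq:index}) with $\epsilon=1$. The sum and the difference of two forms with $\epsilon=1$ are forms with $\epsilon=0$. This proves (3).
\end{proof}

\subsection{Spin manifolds with $H_2(M)\cong\z$}

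\begin{proof}[Proof of Theorem \ref{thm:one}]
Put $k=d+6l$. Let $e_0,e_1$ be the basis of $P$ dual to $p,x^2$. Then $Q=P/\z u$ with $u=2ke_0+de_1$. By Proposition \ref{prop:witt}(1), $\Sigma(P)\cong\z^4$, with coordinates $\sigma$ and
$$s(\sigma,\psi)=\Big(\frac{\psi(p,p)-\sigma}8,\ \frac{\psi(x^2,x^2)-\psi(x^2,p)}2,\ \psi(x^2,x^2)\Big).$$
For a linear form $\int$ with $\int L_2=\sigma$ we have
\begin{equation}\label{eq:In}
I(n):=\int e^{nx}\hat A=\frac{n^4}{24}\int x^4-\frac{n^2}{24}\int px^2+\frac1{224}\Big(\int p^2-\sigma\Big).
\end{equation}
The even integer-valued polynomials of degree at most $4$ have the basis $1$, $n^2$, $(n^4-n^2)/12$. So $s$ identifies the quotient of $\Sigma(P)$ by the forms with $\epsilon=0$ with $\z/28\times\z/12\times\z/2$.

By Proposition \ref{prop:witt}(2), we obtain $\K(M,D)$ by dividing further by $[u,e_1]$, $2\gamma(u)$ and $\gamma(u)-[u,e_0]$. The coordinates of these elements are
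$$(0,6l,0),\qquad(k^2,\ d^2-2dk,\ 0),\qquad\Big(\frac{k^2-k}2,\ \frac{d^2-2dk+d}2,\ d\Big).$$
This agrees with the presentation in \cite[(8.1)]{KS}.

We have $\chi_M(nx)=d(n^3-n)/6-ln$. The polynomial $I(n)=d(n^4-n^2)/24-ln^2/2$ satisfies (\ref{eq:index}) with $\epsilon=1$, because
$$I(n)+\tfrac12\chi_M(nx)=d\binom{n+2}4-l\binom{n+1}2 .$$
By (\ref{eq:In}) it has $\int x^4=d$, $\int px^2=d+12l$ and $\int p^2=\sigma$. So $\delta$ has coordinates $(0,6l,d)$, which equals $(0,0,d)$ in $\K(M,D)$. In particular $\delta=1$ if $d$ is even.

Let $d$ be odd, and let $g_1,g_2,g_3$ be the standard generators after localizing at $2$. The first two relations give $2lg_2=0$ and $g_1=g_2$. The third then gives
$$g_3=\tfrac12\big((k-d)^2-(k-d)\big)g_2=(18l^2-3l)g_2=lg_2 .$$
So $\K(M,D)_{(2)}\cong\z/\gcd(2l,4)$, and $\delta$ is $l$ times a generator. This proves the general statements.

For the quintic we have $d=5$, $k=-25$ and $l=-5$. The second relation is $(625,275,0)$, which kills the $7$-primary and $3$-primary parts. So $\K(X_5,D)=\langle\delta\rangle\cong\z/2$ and $\K(X_5)=0$. Hence $\m(X_5)$ embeds in the automorphism group of the finitely generated abelian group $E$, and is residually finite. Its center is trivial by Theorem \ref{thm:free}(4), which is proved below.
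\end{proof}

\begin{rem}\label{rem:check}
Theorem \ref{thm:one} contradicts \cite[Theorems 2.5, 9.1 and 9.4]{KS}. In the proof of \cite[Theorem 9.1]{KS}, the factor $e^{z/2}$ in a spin$^c$ index is omitted on the grounds that $z^2=0$. The terms linear in $z$ survive, and they are the term $\chi_M/2$ in (\ref{eq:index}).

Here is a direct proof that $\delta\ne1$ for the quintic. Otherwise some loop of diffeomorphisms would be non-trivial in the fundamental group of the frame bundle. It would give a bundle $Y\to S^2$ with fibre $X_5$ and non-spin total space. Then $w_2(Y)$ is the reduction of the class $t$ dual to the fibre, and $\sign Y=0$. Extend $x$ to $Y$. The class $a=p_1/2+10x^2$ vanishes on the fibre, so $a^2=0$. With $I(n)=\langle e^{nx}\hat A,[Y]\rangle$, formula (\ref{eq:In}) gives
$$0=\tfrac18\big(\langle a^2,[Y]\rangle-\sign Y\big)=178\,I(0)-180\,I(1)+30\,I(2).$$
The spin$^c$ index $I(n)+\frac12\chi_{X_5}(nx)$ is an integer, and $\chi_{X_5}(nx)=0,5,15$ for $n=0,1,2$. So the right-hand side is odd, a contradiction.
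\end{rem}

\section{Group theoretic properties}\label{sec:gp}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
By Lemma \ref{lem:U}, the twists generate $\G_0/\K(M,D)\cong U(E)$. By Theorem \ref{thm:KD}, the twists $\mathbf t_x$ with $x\in R$ generate $\K(M,D)$. Proposition \ref{prop:seq} gives $\G/\G_0\cong\Omega_7$.

By Lemmas \ref{lem:build} and \ref{lem:seifert}, the triple $(F,\beta,\varphi)$ of \S\ref{sec:gen} is the form of a full filling of $\mathbf w$. If $\mathbf w$ acts trivially on $E$, Lemma \ref{lem:reduce} gives $\mathbf w=\Theta_R(S(\mathbf w))$. Since $\delta$ acts trivially on $E$, both criteria follow from Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}(4)]
The group $\G=\G_0$ acts trivially on $R=Q$. By Proposition \ref{prop:theta}, $\K(M)$ is central in $\G/\langle\delta\rangle$. The quotient is $U(E)$, and it suffices to show that its center is trivial. We have
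\begin{equation}\label{eq:rkQ}
\operatorname{rank}Q\ge\binom{r+1}2+1-r=\binom r2+1>0 .
\end{equation}
So $\Sp(E/R)$ acts faithfully on $\Hom(E/R,Q_0)$. It fixes no non-zero element, since the coinvariants of $E/R$ vanish. Now apply Lemma \ref{lem:U}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
The ring $H^*(B;\q)$ is polynomial on $H^2(M;\q)$ and the Pontrjagin classes, and $\Omega_n\otimes\q$ is dual to $H^n(B;\q)$. In particular $\Omega_7$ is finite, and (\ref{eq:rkQ}) holds for all $M$.

The space $R\otimes\q$ is dual to $\mathfrak a=\ker(H^4(B;\q)\to H^4(M;\q))$. By Proposition \ref{prop:witt}, $\Sigma(R)$ has finite index in $\z\oplus\Gamma(R)$. So $\K(M)\otimes\q=\K(M,D)\otimes\q$ is dual to the kernel of
$$\q\oplus\Sym^2\mathfrak a\to H^8(B;\q),\qquad(s,y)\mapsto sL_2+y .$$
As $L_2$ involves $p_2$, this kernel lies in $\Sym^2\mathfrak a$. Either $\mathfrak a=\mathfrak q$, or $\mathfrak a=\mathfrak q\oplus\q(p_1-a)$ with $a\in\Sym^2H^2(M;\q)$. In the second case $p_1-a$ can replace $p_1$ as a polynomial generator. So in both cases the kernel lies in $\Sym^2\mathfrak q$. This gives the rank of $\K(M)$.

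By (\ref{eq:rkQ}), $\mathcal V(M)$ is finite exactly when $b_3(M)=0$. Finally $\dim\mathfrak q\ge\binom r2$, so
$$\dim\Sym^2\mathfrak q-\dim\Sym^4H^2(M;\q)\ \ge\ r(r^3-6r^2-r-6)/12 .$$
This is positive for $r\ge7$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ab}]
Choose $a\in E$ with $\mu(a)=1$ and $\xi\colon E/R\to\z$ with $\xi(a)=1$. The subgroup $A=R+\z a$ is admissible. Let $u,u'\in Q_0$. The element
$$h=\mathbf t_{a+u}\mathbf t_a^{-1}=\Theta_A(0,\gamma(u)+[a,u])$$
lies in $\T(M,D)$. By Lemma \ref{lem:U} there is $g\in\T(M,D)$ acting on $E$ by $y\mapsto y+\xi(y)u'$. Proposition \ref{prop:theta} gives
$$ghg^{-1}h^{-1}=\Theta_A(0,[a+u',u]-[a,u])=\Theta_R(0,[u,u']).$$
The elements $(0,[u,u'])$, together with $\Phi(\hp^2)$, span $\Sigma(R)\otimes\q$. So the commutator subgroup of $\T(M)$ has finite index in $\K(M)$. Hence
$$H_1(\T(M);\q)\cong\mathcal V(M)\otimes\q\cong\Hom(H_3(M),Q)\otimes\q.$$
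If $M$ is K\"ahler, $H^4(B;\q)\to H^4(M;\q)$ is onto by the hard Lefschetz theorem. So equality holds in (\ref{eq:rkQ}).
\end{proof}

\section{Appendix: The bordism groups for free $\pi$}

Let $\pi$ be free and put $K=K(\pi,2)$. Choose a basis $x_1,\dots,x_r$ of $H^2(K)=H^2(M)$ such that $c=0$ or $c=x_1$. The groups $\Omega_n$ are the spin bordism groups of $K$, twisted by the line bundle with Chern class $c$. In the Atiyah--Hirzebruch spectral sequence, $E^2_{i,j}=H_i(K;\Omega_j^{\mathrm{spin}})$ vanishes for odd $i$. The differentials $d_2$ leaving the rows $j=0,1$ are dual to $Sq^2+c\,\cup$, preceded by reduction modulo $2$ when $j=0$ \cite{Te}.

\begin{lem}\label{lem:67}
We have $\Omega_5=\Omega_7=0$, and $\Omega_6$ is torsion-free. The image of $\Omega_8\to H_8(K)$ is the kernel of $d_2$.
\end{lem}

The vanishing of $\Omega_7$ is also contained in \cite[Theorem 6]{Kr18}.

\begin{proof}
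We have $Sq^2x_i^j=jx_i^{j+1}$. By the K\"unneth theorem, the differential $Sq^2+c\,\cup$ on $\z/2[x_1,\dots,x_r]$ is exact in positive degrees. The only terms of total degree $5$ and $7$ are $E^2_{4,1}$ and $E^2_{6,1}$, and they vanish on the third page. This gives the first and the last claim.

Let $\mathrm{Th}$ be the Thom spectrum of the twisting line bundle, with Thom class in degree $0$. The map $M\mathrm{Spin}\to ko$ is $8$-connected, so $\Omega_n=ko_n(\mathrm{Th})$ for $n\le7$. In the exact sequence
$$ko_5(\mathrm{Th})\to ko_6(\mathrm{Th})\to ku_6(\mathrm{Th})$$
the first group is zero. The last is torsion-free, since $\mathrm{Th}$ has only even cells.
\end{proof}

The following statement is of Hattori--Stong type.

\begin{prop}\label{prop:HS}
A linear form $\int\colon H^8(B;\q)\to\q$ is given by a closed $B$-manifold if and only if $\int L_2$ and all the numbers $I(x)=\int e^{x+c/2}\hat A$ for $x\in H^2(K)$ are integers.
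\end{prop}

\begin{proof}
The conditions are necessary by the index theorem. A linear form is determined by $\int L_2$ and the polynomial $I$, and $\hp^2$ has $\int L_2=1$ and $I=0$. So it suffices to realize every integer-valued polynomial $I$ of degree at most $4$ with $I(-c-x)=I(x)$. We write $x=\sum n_ix_i$, and $I_j$ for the homogeneous part of degree $j$.

Sending $z$ to $\langle e^x,z\rangle$ identifies $H_*(K)$ with the integral span of the products of the $n_i^j/j!$. The cap product with $c$ becomes the directional derivative $\partial_c$. The polynomial $I$ is an integral combination of products of binomial coefficients
$$\binom{n_i}j=\frac{n_i^j}{j!}-\frac{j-1}2\cdot\frac{n_i^{j-1}}{(j-1)!}+\cdots\qquad(j\ge1).$$
So $I_4\in H_8(K)$ and $2I_3\in H_6(K)$, and modulo $2$ the latter is the image of $I_4$ under the dual of $Sq^2$. The symmetry of $I$ gives $2I_3=\partial_cI_4$. Hence $d_2I_4=0$. By Lemma \ref{lem:67}, after subtracting the polynomial of a closed $B$-manifold we have $I_4=0$, and then $I_3=0$.

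Next we realize some polynomials of degree at most $2$. Let $\ell$ and $\ell'$ be integral linear forms on $H^2(K)$. We specify a $B$-structure by the image of $x$, and we denote the standard generators of $H^2$ of the factors by $h_i$.
\begin{enumerate}
\item A spin manifold with $\hat A$-genus $1$ gives $I=1$.
\item Let $\ell(c)=\ell'(c)=0$. Then $(S^2)^4$ with $x\mapsto\ell(x)(h_1+h_2+h_3)+\ell'(x)h_4$ gives $\ell^3\ell'$. The manifold $\cp^3\times S^2$ with $x\mapsto\ell(x)h_1+\ell'(x)h_2$ gives $(\ell^3-\ell)\ell'/6$. So $\ell\ell'$ is realized.
\item Let $\ell(c)=1$ and put $u_\ell=\ell(\ell+1)/2$. Then $\cp^2\times\cp^2$ with $x\mapsto\ell(x)(h_1+h_2)$ gives $u_\ell^2$. The manifold $\cp^4$ with $x\mapsto\ell(x)h_1$ gives $(u_\ell^2-u_\ell)/6$. So $u_\ell$ is realized.
\end{enumerate}

If $c=x_1$, we subtract integer multiples of $u_\ell$, for $\ell=n_1+n_j$ with $j>1$ and for $\ell=n_1$, until $I_2$ is independent of $n_1$. In both cases the symmetry now gives $2I_1=\partial_cI_2=0$. So $I$ is an integer plus an integer-valued quadratic form in the coordinates which vanish on $c$. This is realized by (1) and (2).
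\end{proof}

\end{document}
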